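\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Isom}{\mathrm{Isom}}

\title[Finite quotients and Mostow rigidity]{Finite quotients, geodesic hypersurfaces,\\ and Mostow rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a uniform arithmetic lattice of simplest type in $\Isom(\Hyp^n)$, where $n\geq4$. This paper shows that every finitely presented, residually finite group with the same profinite completion as $\Gamma$ is conjugate, inside the completion, to a subgroup of $\Gamma$. Hence every closed arithmetic hyperbolic manifold of even dimension $n\geq 4$ is determined among closed hyperbolic $n$--manifolds by the finite quotients of its fundamental group. For $n=4$, the lattice $\Gamma$ is determined by its finite quotients among all finitely presented, residually finite groups. The same results hold for cocompact reflection groups.
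\end{abstract}

\maketitle

\section{Introduction}

By Mostow rigidity, a closed hyperbolic manifold of dimension at least three can be rebuilt from its fundamental group. One would like to rebuild it from the finite quotients of that group. For a finitely generated group $\Gamma$, these quotients carry the same information as the profinite completion $\wh\Gamma$.

Much is now known in dimension three. Liu proved that the completion determines a finite-volume hyperbolic $3$--manifold up to finite ambiguity \cite{Liu-almost}. He then showed that it determines the volume and the arithmetic invariants of a uniform lattice, if $p$--adic Borel regulators are injective \cite{Liu-volume}. Xu has since proved that lattices in $\mathrm{PSL}(2,\mathbb{C})$ are distinguished from one another by their completions, and that $\mathrm{Out}(\wh\Gamma)\cong\mathrm{Out}(\Gamma)$ for them \cite{Xu}; see also Hou \cite{Hou}. Certain small arithmetic lattices are distinguished from all other finitely generated, residually finite groups, by Bridson, McReynolds, Reid, and Spitler \cite{BMRS}.

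These proofs rely on pseudo-Anosov flows or on $\mathrm{PSL}(2,\mathbb{C})$--representations. A closed hyperbolic manifold of even dimension has nonzero Euler characteristic, so it has no suspension flow to work with. Nor can one appeal to a general principle, since there are non-isomorphic uniform lattices in $\mathrm{PU}(n,1)$ with isomorphic completions \cite{Stover}. For real hyperbolic lattices of higher dimension, some coarser invariants are known to be profinite, such as uniformity among good lattices \cite{Kammeyer}.

\begin{question}\label{question}
Let $\Gamma$ be a lattice in $\Isom(\Hyp^n)$, $n\geq4$. Which residually finite groups have the same profinite completion as $\Gamma$?
\end{question}

We say that a uniform lattice is \emph{filled by hypersurfaces} if it preserves a locally finite family of hyperplanes in $\Hyp^n$ with bounded complementary regions. This is a commensurability invariant. Cocompact reflection groups have this property. So do uniform arithmetic lattices of simplest type, because their rational hyperplanes are dense and have cocompact stabilizers \cite{BHW}. When $n$ is even, all arithmetic lattices are of simplest type.

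\begin{theorem}\label{intro-four}
Every uniform arithmetic lattice in $\Isom(\Hyp^4)$, and every cocompact reflection group in $\Isom(\Hyp^4)$, is determined by its finite quotients among all finitely presented, residually finite groups.
\end{theorem}

In all dimensions $n\geq 4$, we reduce Question \ref{question} for finitely presented groups to a question about subgroups of $\Gamma$.

\begin{theorem}\label{intro-all}
Let $\Gamma$ be a uniform lattice in $\Isom(\Hyp^n)$, $n\geq4$, which is filled by hypersurfaces. For any finitely presented, residually finite group $\Delta$, every isomorphism $\wh\Delta\to\wh\Gamma$ is induced by an embedding $\Delta\to\Gamma$, up to conjugation in $\wh\Gamma$.
\end{theorem}

\begin{corollary}\label{intro-mostow}
Let $\Gamma$ be as in Theorem \ref{intro-all}. For any lattice $\Delta$ in $\Isom(\Hyp^n)$, every isomorphism $\wh\Delta\to\wh\Gamma$ is induced by an isometry of $\Hyp^n$, up to conjugation in $\wh\Gamma$. Moreover, $\mathrm{Out}(\wh\Gamma)\cong\mathrm{Out}(\Gamma)$.
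\end{corollary}

In particular, the covolume and the arithmetic invariants of these lattices are profinite invariants. All three statements are contained in Theorem \ref{main}.

For $n\geq5$ we do not claim that the embedding in Theorem \ref{intro-all} is onto. That would say that $\Gamma$ has no finitely presented Grothendieck subgroup, in the sense of \cite{BG}. We also do not treat non-uniform lattices, or groups $\Delta$ that are only finitely generated. The latter distinction can matter in profinite rigidity \cite{BRS}.

\subsection*{Ingredients}
Let $M$ be a closed hyperbolic manifold with fundamental group $G$, and let $H$ be another group with completion $\wh G$. An embedded totally geodesic hypersurface $S$ in $M$ defines a cocycle on $G$, which records the lifts of $S$ crossed by a path. On $\wh G$, its values become measures on a Cantor set. We prove that on $H$ these measures have finite support, up to a coboundary. Thus each element of $H$ crosses finitely many hypersurfaces, and this forces $H$ into a conjugate of $G$.

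The geometric input is a vanishing theorem. After passing to a finite cover, the complement of $S$ has no first cohomology over the skew field of a nilpotent quotient in which $\pi_1(S)$ dies. We prove it by applying an inequality of Donnelly and Xavier \cite{DX} on a nonpositively curved cone-off, of the kind studied in \cite{KM}. The hypothesis $n\geq4$ is needed here.

The class of $S$ then spans a cohomology module of rank one. This rank can be computed from finite quotients, so $H$ sees the same line. It follows that the cocycle has finite support in each nilpotent quotient. Malcev--Neumann series give a bound independent of the nilpotency class; their use is inspired by \cite{Kielak}. The outcome is that $H$ acts on an ordinary tree in each of a sequence of virtually free quotients of $G$.

It remains to make these actions uniform. We pass to a limiting $\R$--tree, as in the work of Paulin and Sela \cite{Paulin,Sela}; compare the recognition of a group from its Dehn fillings in \cite{DG}. The Rips machine produces a splitting of $H$, and Poincar\'e duality in $\wh G$ identifies its cocycle with that of $S$. The final passage from trees to the lattice uses double coset separability. A realization step with the same purpose, for filling curves on a surface, appears in \cite{Hou}.

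\subsection*{Organization}
Sections \ref{Sec-I} and \ref{Sec-II} collect known results. In Section \ref{Sec-isolation}, we prove the vanishing theorem. In Sections \ref{Sec-nilpotent} and \ref{Sec-limit}, we obtain finite support in nilpotent quotients and in their limit. In Sections \ref{Sec-trees} and \ref{Sec-bounded}, we construct the tree actions and bound them. In Section \ref{Sec-realization}, we conjugate $H$ into $G$. Section \ref{Sec-main} completes the proofs.

\section{Preliminary I}\label{Sec-I}
In this section, we fix the geometric setting and describe its profinite completion. A bar denotes closure in a profinite group, and $p$ is a fixed prime. Elements of $\Z_p[[E]]$ or $\wh\Z[[E]]$ are regarded as measures on the profinite set $E$.

\subsection{Special groups}
A lattice filled by hypersurfaces acts properly and cocompactly on the dual cube complex, so it is virtually compact special \cite{BHW,Agol}. Special groups embed in right-angled Artin groups \cite{HW}, so they are residually torsion-free nilpotent.

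\begin{proposition}\label{special}
Let $G$ be a torsion-free, hyperbolic, virtually compact special group, with quasiconvex subgroups $A$ and $B$.
\begin{enumerate}
\item The group $G$ is cohomologically good. The subgroup $A$ is separable, and $\ol A=\wh A$ \cite{HW,WZ}.
\item The set $AB$ is separable \cite{Minasyan}, and $\ol A\cap\ol B=\ol{A\cap B}$ \cite{WZ}. Hence closure commutes with finite intersections of cosets of quasiconvex subgroups.
\item If $A$ is malnormal in $G$, then $\ol A$ is malnormal in $\wh G$. The group $\wh G$ is torsion-free and does not contain $\Z_p^2$ \cite{WZ}.
\item The group $G$ is conjugacy separable, and the centralizer in $\wh G$ of an element of $G$ is the closure of its centralizer in $G$ \cite{MZ,Minasyan-hcs}.
\item If $A$ is malnormal, then $G/\langle\!\langle A'\rangle\!\rangle$ is virtually special for every sufficiently deep finite-index normal subgroup $A'$ of $A$ \cite{Wise,AGM}.
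\end{enumerate}
\end{proposition}

\begin{convention}\label{setting}
Let $\Gamma<\Isom(\Hyp^n)$, $n\geq 4$, be filled by a family of hyperplanes $\mathcal H$. We fix a torsion-free normal subgroup $G$ of finite index with $M=G\backslash\Hyp^3$ orientable. For $U\leq G$ of finite index, put $M_U=U\backslash\Hyp^3$. The images in $M_U$ of the hyperplanes of $\mathcal H$ are its \emph{walls}. An \emph{elevation} of a wall is a component of its preimage in a finite cover. We require the following.
\begin{itemize}
\item[(a)] The injectivity radius of $M$ is at least $\pi$. Each wall of $M$ is embedded and two-sided, with an embedded collar of width $R$ on each side.
\item[(b)] For each wall $S$ of $M$, some wall $\Sigma$ has a dual class in $H^1(M;\Z)$ with nonzero restriction to $S$.
\end{itemize}
Here $R$ is large in terms of $n$ and of the least angle between crossing hyperplanes of $\mathcal H$, as needed in Lemmas \ref{vanishing} and \ref{xi}. We also fix a finitely presented subgroup $H$ of $\Pi=\wh G$ whose inclusion induces $\wh H\cong\Pi$. We put $H_U=H\cap\wh U$, so that $\wh{H_U}=\wh U$.
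\end{convention}

Condition (a) can be arranged by separability. For (b), take a closed geodesic in $S$. Some wall crosses it, since complementary regions are bounded. By double coset separability, there are elevations of the geodesic and of that wall which meet, and whose crossings all have the same sign. Both conditions persist in finite covers.

\subsection{Trees and wall classes}
Let $S$ be a wall of $M$. Its group $W$ is quasiconvex and malnormal, so $P=\ol W$ is malnormal in $\Pi$. The lifts of $S$ are dual to an oriented tree $T_S$ with edge set $G/W$. The inverse limit $\wh T_S$ of the finite graphs $U\backslash T_S$ is a profinite tree with edge space $\Pi/P$.

A \emph{subtree} of a profinite tree is a nonempty closed connected subgraph. We recall three facts from \cite[Sections 2.4 and 4.1]{Ribes}. A nonempty intersection of subtrees is a subtree. A nonempty fixed point set is a subtree. Every invariant subtree contains a minimal invariant subtree, and if the latter is not a vertex, it is the only one in the whole tree.

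Two vertices of a profinite graph are \emph{at finite distance} if a finite edge path joins them. This partitions the graph into \emph{discrete components}. Those of a profinite tree are ordinary trees.

For a vertex $v$ of $T_S$, the chains $[v,gv]$ form a cocycle $G\to\Z[G/W]$. Its class $c_S$ is the \emph{wall class} of $S$. We use the same symbol for its images in other coefficient modules, and the same construction for walls of $M_U$. Poincar\'e duality and Shapiro's lemma identify $H^1(G;\Z[G/W])$ with $H_{n-1}(W;\Z)$, and $c_S$ with $[S]$. So, for an elevation $S'$ of a wall $S$, the transfer satisfies
\begin{equation}\label{transfer}
\mathrm{tr}(c_{S'})=\deg(S'\to S)\cdot c_S.
\end{equation}
For a profinite $\Pi$--module, the first cohomology groups of $G$, $H$, and $\Pi$ coincide, because cocycles extend continuously.

\begin{lemma}\label{duality}
For closed subgroups $C$ of $\Pi$, there are natural isomorphisms
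$$H^1(\Pi;\Z_p[[\Pi/C]])\cong H_{n-1}(C;\Z_p).$$
This module is zero if $C$ is abelian. It is $\Z_p\cdot c_S$ if $C=P$, and it injects into $\Z_p\cdot c_S$ if $C\leq P$.
\end{lemma}

\begin{proof}
The left side is the inverse limit of $H^1(G;\Z_p[G/U])\cong H_{n-1}(U;\Z_p)$ over the open subgroups $\wh U\geq C$. By goodness, this is the right side. An abelian $C$ has $p$--cohomological dimension at most $1$, by Proposition \ref{special} (3). The open subgroups of $P$ have $H_{n-1}\cong\Z_p$, by goodness of $W$, and the maps between these modules are injective. This proves the last two assertions.
\end{proof}

\section{Preliminary II}\label{Sec-II}
In this section, we recall what we need about nilpotent group rings and $\R$--trees.

\subsection{Nilpotent group rings}
Let $Q$ be a finitely generated torsion-free nilpotent group. The ring $\Z[Q]$ is a Noetherian domain, and we denote its skew field of fractions by $D(Q)$. The units of $\Q[Q]$ are the \emph{monomials}, that is, the nonzero scalar multiples of group elements. Groups act on coefficient rings from the left, so cohomology groups are right modules.

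\begin{proposition}\label{nilpotent}
Let $X$ be a finite complex with a homomorphism $\pi_1(X)\to Q$.
\begin{enumerate}
\item The $L^2$--Betti number $b^{(2)}_j(X;Q)$ equals $\dim H^j(X;D(Q))$. It does not increase if the homomorphism is lifted along a surjection $Q'\to Q$ of finitely generated torsion-free nilpotent groups.
\item Let $\pi_1(X)\to\Omega$ be a homomorphism, and let $\Omega_k$ be the quotients of $\Omega$ by a descending chain of normal subgroups with trivial intersection. If the $\Omega_k$ are finite or nilpotent, then $b_j^{(2)}(X;\Omega_k)\to b_j^{(2)}(X;\Omega)$.
\item Profinite completion is exact on finitely generated $\Z[Q]$--modules, and agrees with extension of scalars to $\wh\Z[[\wh Q]]$. Each such module embeds in its completion, and its submodules are closed in the profinite topology.
\end{enumerate}
\end{proposition}

For the equality in (1) and for (2), see \cite[Chapters 10 and 13]{Lueck} and \cite{DLMSY}. For the inequality in (1), it suffices to treat a central kernel $\langle z\rangle\cong\Z$. A linear relation over $\Z[Q']$, divided by the largest possible power of $z-1$, gives a relation over $\Z[Q]$. So ranks of matrices can only drop on passing to $Q$. Part (3) follows from P.~Hall's theorem that all these modules are residually finite \cite{Hall}.

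\subsection{Real trees}
A \emph{morphism} of $\R$--trees is an equivariant map which is isometric on the pieces of a finite subdivision of any arc. All our arcs are nondegenerate. A subtree $Y$ is \emph{indecomposable} if, for any arcs $I,J\subset Y$, the arc $J$ is covered by a finite chain of translates of $I$ in which consecutive members share an arc.

\begin{proposition}\label{rips}
Let a finitely presented group act on an $\R$--tree $T$ with a hyperbolic element $g$.
\begin{enumerate}
\item There is a morphism $T'\to T$, isometric on the axis of $g$, where $T'$ is a graph of actions made of simplicial edges and indecomposable subtrees. The stabilizer of each indecomposable subtree acts on it with dense orbits. If there are no indecomposable subtrees, which can be arranged when $T$ is simplicial, then $T'$ is simplicial with finitely generated edge stabilizers. See \cite{LP} and \cite[Proposition 1.25]{Guirardel}.
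\item Suppose that $T$ is minimal, and that every arc contains an arc all of whose subarcs have the same stabilizer. Then $T$ is a line, or the group splits over a subgroup which is $E$--by--cyclic, where $E$ fixes an arc \cite[Theorem 9.5]{BF}.
\end{enumerate}
\end{proposition}

\section{Isolation of a hypersurface}\label{Sec-isolation}
In this section, we show that the complement of a wall is virtually acyclic in degree one (Lemma \ref{isolation}). The group $H$ plays no role yet.

\begin{definition}\label{isolated}
Let $S$ be a wall of $M_U$, with group $W\leq U$. Denote by $Q_k$ the largest torsion-free nilpotent quotient of $U/\langle\!\langle W\rangle\!\rangle$ of class at most $k$. We call $S$ \emph{isolated} if, for some $k$, every component $A$ of $M_U\setminus S$ has noncyclic image in $Q_k$ and satisfies $H^1(A;D(Q_k))=0$.
\end{definition}

By Proposition \ref{nilpotent} (1), the condition then holds for all larger $k$.

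\begin{lemma}\label{isolation}
Every wall of a finite cover of $M$ has an isolated elevation in a further finite cover.
\end{lemma}

We need two preparations. Let $S$ be a wall of $M$. Cut a finite cover of $M$ along the full preimage of $S$, and let $N$ be one of the pieces. Denote by $N^c$ the space obtained by coning off each component of $\partial N$. Let $\widetilde N\to N$ be the cover with deck group $\pi_1(N^c)$.

\begin{lemma}\label{vanishing}
The space $N^c$ is aspherical. On any covering space $Z$ of $\widetilde N$, an $L^2$ one-form which is closed and coclosed, with zero normal component along $\partial Z$, must vanish.
\end{lemma}

\begin{proof}
Let $r$ be the distance to the boundary. On the collar, the metric is $dr^2+\cosh^2(r)\,g_0$, where $g_0$ is hyperbolic with injectivity radius at least $\pi$. For $r\leq1$, replace $\cosh r$ by its tangent line at $r=1$, continued until it vanishes. Smooth the result to a convex function $f$ with $f(r)=\cosh r$ for $r\geq2$. The metric $dr^2+f(r)^2g_0$ is nonpositively curved. Near the zero of $f$, its completion is the Euclidean cone over $\sinh^2(1)\,g_0$, which is a $\mathrm{CAT}(1)$ metric. By Berestovskii's theorem \cite[II.3.14]{BH}, we obtain a locally $\mathrm{CAT}(0)$ metric on $N^c$. Its universal cover contains the part $\{r\geq2\}$ of $\widetilde N$, with the original metric.

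We claim that there is a constant $C$, depending only on $n$, such that
\begin{equation}\label{gap}
\|\alpha\|\leq C\,(\|d\alpha\|+\|d^*\alpha\|)
\end{equation}
for every one-form $\alpha$ on $Z$ which has zero normal component along $\partial Z$, and has compact support in $\{r\geq5\}$ or in $\{r<R\}$.

Consider the first region. Let $b$ be the distance from a cone point $o$ of the universal cover of $N^c$. If $r(x)\geq5$, the ball of radius $3$ about $x$ is a hyperbolic ball. Let $x'$ be the point of $[x,o]$ at distance $2$ from $x$. Let $\Theta$ be the hyperplane in that ball which is orthogonal to $[x,o]$ at $x'$. Near $x$, we have
$$b(x')+\mathrm{dist}(\cdot,\Theta)\leq b\leq b(x')+\mathrm{dist}(\cdot,x'),$$
with equality at $x$. The first inequality holds because the convex set $\{b\leq b(x')\}$ lies behind $\Theta$. These two-sided barriers show that $b$ is $C^{1,1}$ on $\{r\geq5\}$. Almost everywhere, its Hessian has one zero eigenvalue and $n-1$ eigenvalues in $[\tanh2,\coth2]$.

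Pull $b$ back to $Z$. Put $V=\nabla b$, and let $Y$ be the vector field dual to $\alpha$. Integrating the divergence of $\frac12|\alpha|^2V-\alpha(V)Y$ gives the identity of \cite{DX}:
$$\int\tfrac12|\alpha|^2\,\mathrm{div}V-\mathrm{Hess}\,b\,(Y,Y)=\int\alpha(V)\,\mathrm{div}Y-d\alpha(V,Y).$$
The left side is at least $\frac12((n-2)\tanh2-\coth2)\|\alpha\|^2\geq\frac13\|\alpha\|^2$. The right side is at most $\|\alpha\|(\|d\alpha\|+\|d^*\alpha\|)$. This proves (\ref{gap}) in the first region.

In the second region, put $u=-\int_r^R\alpha(\partial_r)$ and $\beta=\alpha-du$. Then $\beta$ is tangential, and $\beta=-\int_r^R\iota_{\partial_r}d\alpha$. In terms of $g_0$, the $L^2$ norms of functions and of tangential one-forms have weights $\cosh^{n-1}r$ and $\cosh^{n-3}r$. For $a>0$, the operator $\varphi\mapsto\int_r^\infty\varphi$ is bounded on $L^2([0,\infty),e^{ar}dr)$. Since $n\geq4$, we get $\|u\|\leq C\|\alpha\|$ and $\|\beta\|\leq C\|d\alpha\|$. The boundary condition gives $\|\alpha\|^2=\langle d^*\alpha,u\rangle+\langle\alpha,\beta\rangle$, and (\ref{gap}) follows.

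By completeness, (\ref{gap}) extends to $L^2$ forms supported in the same regions. Let $\omega$ be a form as in the statement. Choose $\chi(r)$ equal to $1$ for $r\leq5$ and to $0$ for $r\geq R-1$, with $|\chi'|\leq2/(R-6)$. Applying (\ref{gap}) to $\chi\omega$ and $(1-\chi)\omega$ gives $\|\omega\|\leq 8C\|\omega\|/(R-6)$. As $R$ is large, $\omega=0$.
\end{proof}

\begin{lemma}\label{xi}
Let $S_1$ be an elevation of $S$ in $M_U$. There are a finite cover $M_{U'}$ of $M_U$, an elevation $S'$ of $S_1$, and a class $\xi\in H^1(M_{U'};\Z)$ which vanishes on $S'$ and on no other elevation of $S$.
\end{lemma}

\begin{proof}
Take $\Sigma$ as in Convention \ref{setting} (b), and a closed $(n-2)$--form $\alpha$ on $S$ with $\int_{S\cap\Sigma}\alpha=1$. Let $\Sigma_1$ be the union of the elevations of $\Sigma$ in $M_U$ that meet $S_1$. Let $C$ be the integral of $|\alpha|$ over the intersection of $\Sigma_1$ with the preimage of $S$.

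Put $Y=S_1\cup\Sigma_1$. Its universal cover $\widetilde Y$ is a tree of hyperplanes. A geodesic of $\widetilde Y$ maps to a broken geodesic of $\Hyp^n$. Its breaks are at least $2R$ apart, and its angles are no smaller than the least angle in $\mathcal H$. Since $R$ is large, these paths are uniform quasi-geodesics. So $E=\pi_1(Y)$ is a quasiconvex subgroup of $U$.

Consider a lift of $S$ to $\Hyp^3$ which is not one of the hyperplanes of $\widetilde Y$, with stabilizer $W_0$ in $G$. We claim that $W_0\cap E$ has infinite index in $W_0$. Otherwise it is one-ended. By malnormality, it meets the edge groups of the splitting of $E$ trivially. So it stabilizes a hyperplane of $\widetilde Y$, which must then be the given lift, a contradiction.

Only finitely many $E$--orbits of such lifts meet $\widetilde Y$. By separability, there is a finite-index subgroup $U'$ of $U$ containing $E$, such that $[W_0:W_0\cap U']>C$ for each of them. Now $Y$ lifts homeomorphically to a subset $S'\cup\Sigma'$ of $M_{U'}$. Let $\xi$ be dual to the union of the elevations of $\Sigma$ outside $\Sigma'$. These miss $S'$. For any other elevation $S''$ of $S$, we have
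$$\langle\xi\smile\alpha,[S'']\rangle=\deg(S''\to S)-\int_{S''\cap\Sigma'}\alpha.$$
This is positive, since either $S''$ misses $\Sigma'$, or its degree exceeds $C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{isolation}]
Let the given wall lie over the wall $S$ of $M$. By Proposition \ref{special} (5), we may choose a virtually special quotient $G/\langle\!\langle W'\rangle\!\rangle$, where $W'$ is a deep finite-index subgroup of the group of $S$. Let $U$ be the preimage of a torsion-free special subgroup $U^c$ of finite index. We arrange that $M_U$ dominates the given cover. The kernel of $U\to U^c$ is normally generated by the groups of the elevations of $S$. Hence $U^c$ is the free product of a free group and of the groups $\pi_1(N^c)$, where $N$ runs over the pieces of $M_U$.

Apply Lemma \ref{xi} to an elevation $S_1$ of the given wall. Let $\Omega$ be the image of $U'$ in $U^c\times\Z$, with second coordinate $\xi$. It is residually torsion-free nilpotent, and $\pi_1(S')$ dies in it.

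A component $A$ of $M_{U'}\setminus S'$ is a union of finite covers $N'$ of pieces $N$, glued along the other elevations of $S$. As $N^c$ is aspherical with $H_n(N^c)\neq0$, the image of $\pi_1(N')$ in $\Omega$ is infinite and noncyclic. The associated cover of $N'$ covers $\widetilde N$. Lemma \ref{vanishing} and the $L^2$ Hodge theorem with boundary \cite[Chapter 1]{Lueck} give $b_1^{(2)}(N';\Omega)=0$. The gluing hypersurfaces have infinite image in $\Omega$, so their $b_0^{(2)}$ vanishes. By the Mayer--Vietoris sequence, $b_1^{(2)}(A;\Omega)=0$.

Let $\Omega_k$ be the largest torsion-free nilpotent quotient of $\Omega$ of class at most $k$. By Proposition \ref{nilpotent}, the integers $\dim H^1(A;D(\Omega_k))$ tend to zero, so they vanish for large $k$. The image of $\pi_1(A)$ in $\Omega_k$ is also noncyclic for large $k$. Both properties pass to the group $Q_k$ of Definition \ref{isolated}, which maps onto $\Omega_k$.
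\end{proof}

\section{Wall classes in nilpotent quotients}\label{Sec-nilpotent}
In this section, we show that an isolated wall class has finite support on $H_U$ in each nilpotent quotient (Lemma \ref{levelwise}). Throughout, $S$ is an isolated wall of $M_U$ with group $W$, and $k$ is large enough for Definition \ref{isolated}. Denote by $L_k$ the image of $H_U$ in $\wh Q_k$.

\begin{lemma}\label{rankone}
The module $H^1(U;\Z[Q_k])$ is freely generated by $c_S$. The inclusion of $L_k$ induces $\wh L_k\cong\wh Q_k$, and $\dim H^1(H_U;D(L_k))=1$.
\end{lemma}

\begin{proof}
Let $A$ be a component of $M_U\setminus S$, with image $Q_A$ in $Q_k$. A cocycle $\pi_1(A)\to\Z[Q_k]$ is a coboundary over $D(Q_k)$, so it factors through $Q_A$. Since $Q_A$ is a Poincar\'e duality group of dimension at least two, $H^1(Q_A;\Z[Q_k])=0$. Thus $H^0(A;\Z[Q_k])$ and $H^1(A;\Z[Q_k])$ both vanish. The Mayer--Vietoris sequence identifies $H^0(W;\Z[Q_k])=\Z[Q_k]$ with $H^1(U;\Z[Q_k])$, and $1$ with $c_S$.

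Let $Q'$ be a torsion-free nilpotent quotient of $U$ lying over $Q_k$. By Proposition \ref{nilpotent} (1) and the same sequence,
\begin{equation}\label{jump}
\dim H^1(U;D(Q'))=\dim H^0(W;D(Q')).
\end{equation}
This number is $1$ if $W$ dies in $Q'$, and $0$ otherwise.

Next, consider any torsion-free nilpotent profinite quotient of $\wh U$. Let $Q'$ and $L'$ be the images of $U$ and $H_U$ in it. Then
$$\dim H^1(U;D(Q'))=\dim H^1(H_U;D(L')).$$
Indeed, by Proposition \ref{nilpotent} (2), both sides are limits of normalized first Betti numbers of corresponding finite-index subgroups. These Betti numbers depend only on the completions.

Applying this to $\wh Q_k$ gives $\dim H^1(H_U;D(L_k))=1$. Now apply it to $\wh L_k$, which is a quotient of $\wh{H_U}=\wh U$. By (\ref{jump}), $W$ dies in the image $Q'$ of $U$ in $\wh L_k$. Since $Q'$ has class at most $k$, it equals $Q_k$. We obtain a surjection $\wh Q_k\to\wh L_k$ whose composite with $\wh L_k\to\wh Q_k$ is the identity.
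\end{proof}

\begin{lemma}\label{atoms}
Let $L$ be a finitely generated torsion-free nilpotent group. Let $\mathfrak a\subset\wh\Z[[\wh L]]$ be a finitely generated right $\Z[L]$--submodule of rank one. Suppose that $\mathfrak a$ is closed under restriction of measures to clopen sets. Then $\mathfrak a=zg\,\Z[L]$ for some $z\in\wh\Z$ and $g\in\wh L$.
\end{lemma}

\begin{proof}
We induct on the Hirsch length, the case $L=1$ being clear. Choose a surjection $\theta\colon L\to\Z$, with kernel $K$, and an element $t$ with $\theta(t)=1$. By Proposition \ref{nilpotent} (3), $\wh\Z[[\wh L]]$ is torsion-free over $\Z[L]$. Inverting the nonzero elements of $\Z[K]$ turns $\mathfrak a$ into a free module of rank one over the skew Laurent ring $D(K)[t^{\pm1}]$, which is a principal ideal domain. Choose a generator $a\in\mathfrak a$.

For $m\geq1$, let $\mathfrak a_0$ be the part of $\mathfrak a$ supported on $\theta^{-1}(m\wh\Z)$. By hypothesis, $\mathfrak a=\bigoplus_{0\leq j<m}\mathfrak a_0t^j$. So $\mathfrak a_0$ localizes to a free module of rank one over $D(K)[t^{\pm m}]$, and a generator $a'\in\mathfrak a_0$ also generates the localization of $\mathfrak a$. Hence $a\kappa=a'\kappa't^j$ for some $j$ and some nonzero $\kappa,\kappa'\in\Z[K]$.

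Right multiplication by $\kappa$ is injective, and it commutes with restriction to $\theta$--preimages of clopen sets. So $a$ is supported over one residue class modulo $m$. As $m$ is arbitrary, $a$ is supported on one coset of $\wh K$. After a left translation of $\mathfrak a$, this coset is $\wh K$.

Every element of $\mathfrak a$, multiplied by a suitable nonzero $\kappa\in\Z[K]$, lies in $a\Z[L]$. So it is supported over finitely many integers. It follows that $\mathfrak a=\bigoplus_{j\in\Z}\mathfrak a_Kt^j$, where $\mathfrak a_K=\mathfrak a\cap\wh\Z[[\wh K]]$. The module $\mathfrak a_K$ satisfies the hypotheses for $K$.
\end{proof}

\begin{lemma}\label{levelwise}
There are $z\in\wh\Z^\times$ and $(g_k)\in\varprojlim\wh Q_k$ with the following property. For all large $k$, the submodule $H^1(H_U;\Z[L_k])$ of $H^1(\wh U;\wh\Z[[\wh Q_k]])$ is freely generated over $\Z[L_k]$ by $x_k=c_S\,zg_k$.
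\end{lemma}

\begin{proof}
Put $\mathcal R=\wh\Z[[\wh Q_k]]$. By Lemma \ref{rankone} and Proposition \ref{nilpotent} (3), $H^1(\wh U;\mathcal R)$ is the free module $c_S\mathcal R$, and it is also the completion of $H^1(H_U;\Z[L_k])$. So the latter module is $c_S\mathfrak a$, where $\mathfrak a\subset\mathcal R$ is a finitely generated right $\Z[L_k]$--module of rank one with completion $\mathcal R$.

Let $O$ be an open normal subgroup of $\wh Q_k$. By Lemma \ref{isolation}, there are a finite-index subgroup $U'$ of $U$ mapping into $O$, and an isolated elevation $S'$ of $S$ in $M_{U'}$, of degree $d$ say. After conjugation, its group is $W\cap U'$. For large $k'$, the map $U'\to Q_k$ factors through the corresponding group $Q'_{k'}$. Define $\mathfrak a'\subset\mathcal R'$ as above for $S'$ and $k'$. Let $\mathfrak b$ be the right $\Z[L_k]$--module generated by the image of $\mathfrak a'$ in $\mathcal R$.

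Change of coefficients followed by transfer maps $H^1(H_{U'};\Z[L'_{k'}])$ to $H^1(H_U;\Z[L_k])$. This is compatible with the same operation on the completions. By (\ref{transfer}), we get $d\mathfrak b\subset\mathfrak a$. Since $\mathfrak a'\mathcal R'=\mathcal R'$, the submodules $d\mathfrak b$ and $d\mathfrak a$ of $\mathfrak a$ both have closure $d\mathcal R$. Submodules are closed, so $\mathfrak b=\mathfrak a$.

Thus $\mathfrak a$ is generated by measures supported on $O$. It is therefore closed under restriction to cosets of $O$. As $O$ is arbitrary, Lemma \ref{atoms} gives $\mathfrak a=z_kg_k\Z[L_k]$. Here $z_k$ is a unit, because $\mathfrak a\mathcal R=\mathcal R$. The image of $z_{k+1}g_{k+1}$ lies in $\mathfrak a$, so it equals $\pm z_kg_kl$ for some $l\in L_k$. Adjusting the generators in turn by signs and by elements of $L_{k+1}$ makes them compatible.
\end{proof}

\section{On finite support in the limit}\label{Sec-limit}
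In this section, we prove an algebraic lemma, which shows that the classes $x_k$ have representatives of bounded support.

\begin{lemma}\label{limit}
Let $\Lambda\to L$ be a surjection, with $\Lambda$ finitely presented. Let $L=K_0>K_1>\cdots$ be a central series with infinite cyclic factors and trivial intersection. Suppose that, for $i$ in an infinite set, $H^1(\Lambda;\Q[L/K_i])$ is freely generated by one class $x_i$. Then some class in $H^1(\Lambda;\Q[L])$ maps to $x_i$ times a monomial, for all large $i$ in that set.
\end{lemma}

Give $L$ the lexicographic bi-invariant order, and put $K_{a,i}=K_a/K_i$. For $a\leq b$, consider the formal rational sums over $K_a$ whose support has well-ordered image in $K_{a,b}$ and meets each coset of $K_b$ in a finite set. They form a Malcev--Neumann ring $\mathcal M_{a,b}$. The \emph{$b$--leading part} of a nonzero sum is its restriction to the least coset of $K_b$ meeting its support. Leading parts are multiplicative. We call the sum \emph{$b$--monic} if its $b$--leading part is a monomial. It is then invertible in $\mathcal M_{a,b}$, by a geometric series. We use the same words over $K_{a,i}$, for $i\geq b$.

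The rings $\mathcal M_{a,b}$ increase with $b$, and each nonzero element is $b$--monic for large $b$. So their union is a skew field. Let $D_a$ be its skew subfield generated by $\Q[K_a]$. If $t$ generates $K_a$ modulo $K_{a+1}$, then $D_a$ is the skew field of fractions of the principal ideal domain $D_{a+1}[t^{\pm1}]$. We write coefficients to the right of the powers of $t$.

For $i\geq b$, reduction modulo $K_i$ is a ring homomorphism on $\mathcal M_{a,b}$. So each $y\in D_a$ has a \emph{specialization} $y_i\in D(K_{a,i})$ for all large $i$. Any finite collection of equalities and non-equalities survives specialization for large $i$.

\begin{lemma}\label{monic}
For each vector $y\in D_a^N$ there is some $b$ such that, for all large $i$, some $b$--monic $s_i\in\Q[K_{a,i}]$ satisfies $y_is_i\in\Q[K_{a,i}]^N$.
\end{lemma}

\begin{proof}
We first show that the $b$--monic elements of $\Q[K_{a,i}]$ form a right Ore set. This iterates the argument for monic polynomials in \cite{RSS}. For $a=b$ they are units. We descend on $a$. Let $\mathcal O$ be the localization of $\Q[K_{a+1,i}]$ at its $b$--monic elements. It is right Noetherian and is normalized by $t$.

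Let $s$ be $b$--monic and $x$ arbitrary. After multiplying on the right by powers of $t$, both lie in $\mathcal O[t^{-1}]$, and the coefficient of the lowest power of $t$ in $s$ is a unit. Hence $\mathcal O[t^{-1}]/s\mathcal O[t^{-1}]$ is a Noetherian right $\mathcal O$--module. For some $l$, the element $xt^{-l}$ therefore lies in $\sum_{0\leq j<l}xt^{-j}\mathcal O$ modulo $s\mathcal O[t^{-1}]$. Clearing denominators on the right gives $xs'=sx'$ with $s'$ $b$--monic. This is the Ore condition.

The entries of $y$ are obtained from $\Q[K_a]$ by finitely many ring operations and inversions. Choose $b$ so that all the inverted elements are $b$--monic. A fraction $xs^{-1}$ in the Ore localization whose expansion is $b$--monic has $x$ $b$--monic, so it is a unit there. By induction on the operations, the entries of $y_i$ lie in that localization. Take $s_i$ to be a common denominator.
\end{proof}

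\begin{lemma}\label{line}
Let $y\in D_a^N$ be nonzero. Suppose that, for $i$ in an infinite set, the module $y_iD(K_{a,i})\cap\Q[K_{a,i}]^N$ is generated by one vector $v_i$. Then $yD_a$ contains a vector $w\in\Q[K_a]^N$ such that $w_i$ is $v_i$ times a monomial, for all large $i$ in that set.
\end{lemma}

\begin{proof}
The intersection of $yD_a$ with $D_{a+1}[t^{\pm1}]^N$ is a direct summand. So it has a generator $y'$ with a left inverse. The left inverse specializes. Hence $y'_i$ generates the intersection of its line with $D(K_{a+1,i})[t^{\pm1}]^N$. So does $v_i$, by localization. Therefore
$$v_it^{e_i}=y'_iu_i,\qquad e_i\in\Z,\quad u_i\in D(K_{a+1,i}).$$
List the finitely many coefficients of $y'$ as a vector over $D_{a+1}$. This vector satisfies the hypothesis of the lemma for $a+1$, the generators being the coefficient vectors of $v_it^{e_i}$. Indeed, if $u\in D(K_{a+1,i})$ and $v_it^{e_i}u$ has entries in $\Q[K_{a,i}]$, then $u$ lies in $\Q[K_{a,i}]\cap D(K_{a+1,i})=\Q[K_{a+1,i}]$.

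Iterating, we obtain for every $b>a$ a vector $w\in yD_a$ with two properties. Its entries are finite sums $\sum\sigma w_\sigma$, where the $\sigma$ represent distinct cosets of $K_b$ and $w_\sigma\in D_b$. For large $i$, it satisfies
\begin{equation}\label{depth}
v_ig_i=w_iu_i,\qquad g_i\in K_{a,i},\quad u_i\in D(K_{b,i}).
\end{equation}
In particular, for each $b$, the number of cosets of $K_b$ meeting the support of $v_i$ is bounded independently of $i$.

We may assume that the first entry of $y$ is $1$. Take $b>a$ as in Lemma \ref{monic}. Then $y_is_i$ is a multiple of $v_i$, so the first entry of $v_i$ divides $s_i$. Hence that entry is $b$--monic. Take $w$ for this $b$. Multiply it on the right by an element of $D_b$, so that $w_\sigma=1$ for the least $\sigma$ occurring in its first entry. The $b$--leading part of the first entry in (\ref{depth}) is then $\sigma u_i$. So $u_i$ is a monomial, and $w_i$ is $v_i$ times a monomial.

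Finally, choose $b'$ with $w\in\mathcal M_{a,b'}^N$. If $w$ had infinite support, it would meet infinitely many cosets of $K_{b'}$. Its restriction to each of them is a finite sum, which survives for large $i$. So the supports of $w_i$, and of $v_i$, would meet unboundedly many cosets of $K_{b'}$. This contradicts the bound above.
\end{proof}

\begin{proof}[Proof of Lemma \ref{limit}]
Let $t$ generate $L$ modulo $K_1$, and choose $h_0\in\Lambda$ mapping to $t$. Compute cohomology from a finite presentation of $\Lambda$. Over the principal ideal domain $D_1[t^{\pm1}]$, the cocycles form a direct summand of the cochains. A basis of the cocycles specializes to a basis of the cocycles over $D(K_{1,i})[t^{\pm1}]$, because a diagonalization of the coboundary matrix specializes.

Choose the basis so that the coboundaries are multiples of its first vector. Over $D(K_{1,i})[t^{\pm1}]$, the cohomology is freely generated by $x_i$. So the basis has exactly one other vector $y$, and the class of $y_i$ is a generator too. After multiplying $x_i$ by a power of $t$, we have $x_i=[y_i]u_i$ with $u_i\in D(K_{1,i})$.

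Over any of our Laurent rings, including $\Q[L/K_i]$, division by $t-1$ shows that each class has a unique representative whose value at $h_0$ is constant in $t$. This normalization commutes with specialization, and with right multiplication by constants. For the normalized cocycles, we therefore have $x_i=y_iu_i$.

List the coefficients of the values of $y$ on the generators of $\Lambda$ as a vector over $D_1$. This vector satisfies the hypothesis of Lemma \ref{line}, the generators being the coefficient vectors of $x_i$. Indeed, suppose that $u\in D(K_{1,i})$ and that $x_iu$ takes values in $\Q[L/K_i]$. Since $x_i$ is a free generator of the cohomology, $u$ lies in $\Q[L/K_i]\cap D(K_{1,i})=\Q[K_{1,i}]$. Lemma \ref{line} now provides a multiple of $y$ with values in $\Q[L]$ and with the required specializations.
\end{proof}

\begin{corollary}\label{finite}
Let $S$ be an isolated wall of $M_U$. Let $U\to F$ be a homomorphism to a finitely generated free group, killing $\pi_1(S)$. Denote by $F_p$ the pro--$p$ completion of $F$. Then a nonzero integral multiple of $c_S\in H^1(\wh U;\Z_p[[F_p]])$ has a representative whose values on $H_U$ are finitely supported.
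\end{corollary}

\begin{proof}
Let $L$ be the image of $H_U$ in $\mathcal Q=\varprojlim\wh Q_k$. The kernels of the maps $L\to L_k$ can be refined to a central series with infinite cyclic factors. By Lemmas \ref{levelwise} and \ref{limit}, some cocycle $x\colon H_U\to\Z[L]$ has image $x_km_kl_k$ for all large $k$, where $m_k\neq0$ is an integer and $l_k\in L_k$. (If the series is finite, Lemma \ref{levelwise} suffices.)

The $x_k$ are compatible free generators. So $m_k=m$ is constant, and the $l_k$ define an element $l$ of $\mathcal Q$. Thus $[x]=c_S\,mzgl$ in $H^1(\wh U;\wh\Z[[\mathcal Q]])$, where $g=(g_k)$. The cocycle $x\,(zgl)^{-1}$ represents $mc_S$ and is finitely supported on $H_U$. The lower central quotients of $F$ are torsion-free, so $\wh U\to F_p$ factors through $\mathcal Q$.
\end{proof}

\section{Discrete trees in virtually free quotients}\label{Sec-trees}
In this section, we turn finitely supported cocycles into actions of $H$ on ordinary trees.

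Let $S$ be a wall of $M$, and let $U$ be a normal subgroup of finite index in $G$. Put $F=\pi_1(U\backslash T_S)$. By separability of the vertex and edge groups, $F$ has rank at least two once $U$ is small enough, and we assume this. Let $\wh T_{S,U}$ be the inverse limit of the finite regular $p$--power covers of $U\backslash T_S$. It is a $\Pi$--equivariant quotient of $\wh T_S$. The subgroup $\wh U$ acts on it through a free action of $F_p$. Its edge and vertex spaces fit into an exact sequence
$$0\longrightarrow\Z_p[[E]]\stackrel{\partial}{\longrightarrow}\Z_p[[V]]\longrightarrow\Z_p\longrightarrow0.$$

\begin{lemma}\label{almost}
Let $\Lambda$ have finite index in $H_U$, and let $\nu$ belong to $\Z_p[[E]]$ or $\Z_p[[V]]$. If $(h-1)\nu$ has finite support for every $h\in\Lambda$, then so does $\nu$.
\end{lemma}

\begin{proof}
The closure of the image of $\Lambda$ in $F_p$ is a nonabelian free pro--$p$ group. Choose $h_1,h_2\in\Lambda$ which are independent in its Frattini quotient. Their images generate closed subgroups $C_1,C_2\cong\Z_p$ with $C_1\cap C_2=1$. Outside finitely many $C_j$--orbits, $\nu$ is $C_j$--invariant. An invariant measure for a free $\Z_p$--action is zero, since its values are divisible by every power of $p$. So the support of $\nu$ lies in finitely many $C_j$--orbits, for $j=1,2$. A $C_1$--orbit meets a $C_2$--orbit at most once.
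\end{proof}

\begin{lemma}\label{discrete}
The group $H$ preserves a discrete component of $\wh T_{S,U}$.
\end{lemma}

\begin{proof}
Fix a vertex $v$, and let $c\colon\Pi\to\Z_p[[E]]$ be the cocycle with $\partial c(h)=hv-v$. On $\wh U$, its class is the direct sum of the classes in $H^1(\wh U;\Z_p[[F_p]])$ of the elevations of $S$ in $M_U$. Each of these has an isolated elevation, by Lemma \ref{isolation}. Apply Corollary \ref{finite} to that elevation, and transfer back to $H_U$ using (\ref{transfer}). We obtain an integer $m\neq0$ and a measure $\mu$ such that $mc(h)-(h-1)\mu$ is a finite chain for all $h\in H_U$.

Put $\nu=mv-\partial\mu$. Then $(h-1)\nu$ is the boundary of a finite chain, so $\nu$ has finite support by Lemma \ref{almost}. Assign to each discrete component its total $\nu$--mass. This function is $H_U$--invariant and finitely supported, and its sum is $m$. Hence some finite-index subgroup $\Lambda$ of $H_U$ preserves a discrete component. We may take $\Lambda$ normal in $H$.

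It suffices to show that this component is unique. Suppose that $\Lambda$ preserves the components of $v'$ and $v''$. Write $v''-v'=\partial\mu'$. Since $\partial$ is injective, $(h-1)\mu'=[v'',hv'']-[v',hv']$ for all $h\in\Lambda$. By Lemma \ref{almost}, $\mu'$ is a finite chain. So $v'$ and $v''$ lie in the same component.
\end{proof}

\section{Boundedness of displacement}\label{Sec-bounded}
In this section, we pass from the trees $\wh T_{S,U}$ to $\wh T_S$ (Lemma \ref{bounded}). We first show that splittings of $H$ are visible in the cohomology of $\Pi$. Simplicial actions are without inversions. An edge with stabilizer $B$ determines a cocycle $H\to\Z[H/B]$, which records the edges of its orbit on the path $[v,hv]$.

\begin{lemma}\label{splitting}
\ \begin{enumerate}
\item The group $H$ does not split over an abelian subgroup.
\item Let $f\colon T'\to T$ be a morphism of $H$--trees, with $T'$ simplicial, which is isometric on the axis of a hyperbolic element. Let $e$ be an edge of that axis, with stabilizer $B$. If $H\cap\ol B$ fixes $f(e)$, then the cocycle of $e$ has nonzero class in $H^1(\Pi;\Z_p[[\Pi/\ol B]])$.
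\end{enumerate}
\end{lemma}

\begin{proof}
Consider a one-edge splitting of $H$ over $B$, with cocycle $b$. For an HNN extension, the class of $b$ in $H^1(\Pi;\Z_p[[\Pi/\ol B]])$ is nonzero, since its augmentation is a nonzero homomorphism.

We claim that the class is also nonzero for an amalgam $H_1*_BH_2$ in which neither factor lies in $\ol B$. Choose a finite quotient in which the image of $B$ is proper in the images of both factors. Then $H$ maps onto the amalgam of these images, an infinite virtually free group. So each $\ol{H}_j$ lies in open subgroups of index divisible by any given power of $p$. Hence every $\Pi$--invariant measure on $\Pi/\ol H_1\sqcup\Pi/\ol H_2$ has total mass zero. But if $b$ were the coboundary of $\mu$, then $v-\partial\mu$ would be such a measure, of mass one. This proves the claim.

For (1), let $B$ be abelian. By the above and Lemma \ref{duality}, the splitting is an amalgam with, say, $H_2\leq\ol B$. Then $H_2$ is abelian. The nontrivial group $H_2/B$ is a quotient of $H$, so it is finitely generated and has a nontrivial finite quotient. This contradicts $H_2\leq\ol B$.

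For (2), collapse all edges outside the orbit of $e$. Suppose that the result is an amalgam. At the endpoint of $e$ with stabilizer $H_j$, the axis continues along an edge $he$ with $h\in H_j$. Since $f(he)\neq f(e)$, we have $h\notin\ol B$. So the claim applies.
\end{proof}

\begin{lemma}\label{bounded}
For every wall $S$ of $M$, the group $H$ preserves a discrete component of $\wh T_S$.
\end{lemma}

\begin{proof}
Choose a cofinal chain of finite-index normal subgroups $U_j$ of $G$. Let $T_j$ be the $H$--invariant discrete component of $\wh T_{S,U_j}$ from Lemma \ref{discrete}. Fix a finite generating set of $H$. Let $\lambda_j$ be the minimum, over the vertices of $T_j$, of the largest displacement by a generator. If $\lambda_j$ is bounded along a subsequence, project the corresponding paths to the finite graphs $U_j\backslash T_S$. By compactness, some vertex of $\wh T_S$ is moved a finite distance by each generator, and we are done.

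Suppose then that $\lambda_j\to\infty$. Fix a nonprincipal ultrafilter, to which ``almost all'' refers. The trees $\lambda_j^{-1}T_j$, based at minimizing vertices, converge to an $\R$--tree $T_\infty$ on which $H$ has no fixed point. Choose $g\in H$ hyperbolic on $T_\infty$. Its translation lengths $\ell_j(g)$ on $T_j$ are unbounded. We derive a contradiction in three steps.

\emph{Step 1: Arc stabilizers.} Call a subgroup or an element of $H$ \emph{peripheral} if it lies in a $\Pi$--conjugate of $P$. By malnormality, anything normalizing a nontrivial peripheral subgroup lies in the same conjugate of $P$. A peripheral subgroup fixes an edge of $\wh T_{S,U_j}$, so it acts through a finite group. Hence it fixes a vertex of $T_j$.

Let $e_j$ be edges of $T_j$. The elements fixing $e_j$ for almost all $j$ form a peripheral subgroup. Indeed, lift $e_j$ to $x_jP\in\Pi/P$, and let $x$ be the ultralimit of $x_j$ in $\Pi$. Such an element lies in $xPx^{-1}\wh U_j$ for every $j$, and hence in $xPx^{-1}$.

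Let $B$ fix an arc of $T_\infty$, approximated by segments of $T_j$. For almost all $j$, each element of $B$ translates the middle third of the segment along the segment by $o(\lambda_j)$. So commutators fix the middle edge, and $[B,B]$ is peripheral. Therefore $B$ is peripheral or abelian. Moreover, a non-peripheral element of $B$ is hyperbolic on almost all $T_j$.

If $h$ is hyperbolic on almost all $T_j$, let $E(h)$ be the group of elements preserving its axis in almost all $T_j$. Those fixing the axis pointwise form a peripheral subgroup normalized by $h$. It is trivial, as $h$ is not peripheral. Since $H$ is torsion-free, no element reverses the axis. So $E(h)$ is abelian.

\emph{Step 2: A simplicial resolution.} Take $f\colon T'\to T_\infty$ as in Proposition \ref{rips} (1) for $g$. We claim that $T'$ has no indecomposable subtree $Y$.

Suppose that some $h\neq1$ fixes an arc of such a subtree $Y$. Let $H_Y$ be the stabilizer of $Y$. For any $\gamma\in H_Y$, indecomposability gives a chain of conjugates of $h$, from $h$ to $\gamma h\gamma^{-1}$, in which consecutive members fix a common arc. If $h$ were peripheral, Step 1 would put the whole chain in one conjugate of $P$, and then $H_Y$ would be peripheral. Its elements would be elliptic on $T_\infty$. So it would preserve a distance function or a Busemann function on $T_\infty$. The pullback of this function to $Y$ is continuous, invariant, and nonconstant, contradicting the density of orbits.

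So $h$ is not peripheral. Consecutive members of the chain then commute, and have the same axis in almost all $T_j$. Thus $H_Y\leq E(h)$ is abelian. It follows that $h$ fixes all translates of the arc under $H_Y$, and these cover $Y$.

We have shown that all arcs in an indecomposable subtree have the same stabilizer, which is abelian without nontrivial peripheral elements. If such subtrees exist, collapse the simplicial edges of $T'$ and apply Proposition \ref{rips} (2) to the minimal subtree. It is not a line, since $H$ is not virtually solvable. So $H$ splits over a subgroup which is cyclic, or which normalizes a nontrivial subgroup of one of these stabilizers. In the latter case it lies in some $E(h)$. Both cases contradict Lemma \ref{splitting} (1).

\emph{Step 3: Identification of the cocycle.} Now $T'$ is simplicial. Let $e$ be an edge of the axis of $g$. Its stabilizer $B$ is finitely generated, and it is not abelian by Lemma \ref{splitting} (1). So $B$ is peripheral. Consider segments of $T_j$ approximating $f(e)$. Each generator of $B$ is elliptic and moves the endpoints by $o(\lambda_j)$. Hence $B$ fixes all of the segment except for a length $o(\lambda_j)$. So does $\ol B$, by continuity of the action on $\wh T_{S,U_j}$. Thus $H\cap\ol B$ fixes $f(e)$.

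By Lemmas \ref{splitting} (2) and \ref{duality}, the cocycle of $e$ gives a cocycle $b\colon H\to\Z[\Pi/P]$ whose class in $H^1(\Pi;\Z_p[[\Pi/P]])$ is $mc_S$, for some nonzero $m\in\Z_p$. Let $N$ be the sum of the absolute values of the coefficients of $b(g)$.

Let $K=\ol{\langle g\rangle}$, and let $E_j$ be the edge space of $\wh T_{S,U_j}$. Choose a vertex $v$ on the axis of $g$ in $T_j$. The value of a cocycle at $g$, taken modulo $K$, depends only on its class. So $b(g)$ and $m\,[v,gv]$ have the same image in $\Z_p[[K\backslash E_j]]$.

An element of $K$ taking one edge of $[v,gv]$ to another preserves $T_j$ and commutes with $g$, so it translates the axis. Hence there is no cancellation in the image of $[v,gv]$. Its coefficients are integers whose absolute values sum to $\ell_j(g)$. At most $N$ of them are nonzero, and each one becomes an integer in $[-N,N]$ when multiplied by $m$. This bounds $\ell_j(g)$ independently of $j$, which is the desired contradiction.
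\end{proof}

\section{From trees to the lattice}\label{Sec-realization}
In this section, we combine the trees of all the walls and conjugate $H$ into $G$.

Let $X$ be the graph dual to the arrangement $\mathcal H$, with one vertex for each complementary region. The group $G$ acts freely and cocompactly on $X$. The discrete components of $\wh X=\varprojlim U\backslash X$ are the translates $xX$, for $x\in\Pi/G$. Each wall $S$ of $M$ gives a projection $\pi_S\colon\wh X\to\wh T_S$. For a set $I$ of walls, let $\pi_I$ be the product of these projections.

Call a nonempty closed subgraph $C$ of $\wh X$ \emph{convex} if, for every $I$, the nonempty fibers of $\pi_I|_C$ over vertices are connected. Taking $I=\emptyset$ shows that $C$ is connected.

\begin{lemma}\label{convex}
The graph $\wh X$ is convex, and the projections $\pi_S$ together separate its vertices. If $C$ is convex and a subtree $D$ of $\wh T_S$ meets $\pi_S(C)$, then $C\cap\pi_S^{-1}(D)$ is convex.
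\end{lemma}

\begin{proof}
A fiber of $\pi_I$ in $X$ is dual to an intersection of half-spaces, so it is connected. It is one vertex if $I$ contains all the walls. For vertices $v,v'$ of $X$, the set of $x\in\Pi$ with $\pi_S(xv')=\pi_S(v)$ is empty or is the closure of a coset of a quasiconvex vertex group. By Proposition \ref{special} (2), the fiber of $\pi_I$ through $v$ in $\wh X$ is the closure of its fiber in $X$. The first assertion follows by translation.

Let $\Phi$ be a nonempty fiber of $\pi_I|_C$. Then $\pi_S(\Phi)$ is a subtree, so $\pi_S(\Phi)\cap D$ is empty or connected. The vertex fibers of $\pi_S|_\Phi$ are connected. A partition of $\Phi\cap\pi_S^{-1}(D)$ into two closed subgraphs would therefore descend to $\pi_S(\Phi)\cap D$. So $\Phi\cap\pi_S^{-1}(D)$ is empty or connected.
\end{proof}

\begin{lemma}\label{realization}
The group $H$ is conjugate in $\Pi$ to a subgroup of $G$.
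\end{lemma}

\begin{proof}
We first treat a single element $h\in H$. Put $K=\ol{\langle h\rangle}$. For each wall $S$, let $D_S\subset\wh T_S$ be the fixed subtree of $K$ if it is nonempty, and the minimal $K$--invariant subtree otherwise. In both cases $D_S$ meets every $K$--invariant subtree. By Lemma \ref{bounded}, some path $[v,hv]$ in $\wh T_S$ is finite. In the second case $D_S\subset K[v,hv]$. So, in both cases, $h$ moves each vertex of $D_S$ a finite distance.

Applying Lemma \ref{convex} to one wall at a time shows that $C_h=\bigcap_S\pi_S^{-1}(D_S)$ is nonempty, convex, and $K$--invariant. Let $u$ be a vertex of $C_h$. Each path $[\pi_S(u),\pi_S(hu)]$ is finite. By Lemma \ref{convex} again, the intersection of the preimages of these paths is connected and has finitely many vertices. So $u$ and $hu$ are at finite distance. Thus $h$ preserves every translate of $X$ that meets $C_h$.

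Now fix a wall $S$. We claim that if $xT_S$ and $x'T_S$ share two edges, then $xG=x'G$. We may assume that $x'=1$ and that the edges are $P$ and $aP$, with $a\in G\setminus W$. After changing $x$ within $xG$, we have $x\in P$. Write $x^{-1}aP=a'P$ with $a'\in G$. Then $a'\in PaP\cap G=WaW$, by Proposition \ref{special} (2). After changing $x$ within $xW$, it fixes both edges. Hence $x=1$ by malnormality, proving the claim.

Let $T_H$ be an $H$--invariant discrete component of $\wh T_S$. Since $H$ is dense in $\Pi$, it fixes no vertex, so it has hyperbolic elements on $T_H$. Let $h$ be one, with axis $\ell$. The invariant subtree $K\ell$ has no fixed vertex. So $D_S$ is the minimal invariant subtree, it lies in $K\ell$, and it meets $\ell$. By minimality, $\pi_S(C_h)=D_S$. Hence $\ell$ meets an $h$--invariant translate $xT_S$, and therefore lies in it. By the claim, the coset $xG$ is determined by $h$.

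Given two hyperbolic elements $h$ and $h'$, either their axes share two edges, or the axis of $h^kh'^k$ shares two edges with each of them for large $k$. So the coset $xG$ is the same for all hyperbolic elements. It is therefore fixed by $H$, which means $H\leq xGx^{-1}$.
\end{proof}

\begin{lemma}\label{unique}
If $x\in\Pi$ and $G\cap xGx^{-1}$ is nonabelian, then $x\in G$.
\end{lemma}

\begin{proof}
Choose noncommuting elements of the intersection. Their centralizers $C$ and $C'$ in $G$ are cyclic, with $C\cap C'=1$. By Proposition \ref{special} (4), $x$ lies in $\ol Cg\cap\ol{C'}g'$ for some $g,g'\in G$. By Proposition \ref{special} (2), this is the closure of $Cg\cap C'g'$, which has at most one element.
\end{proof}

\section{Main theorems}\label{Sec-main}
In this section, we prove the following statement. It contains Theorems \ref{intro-four} and \ref{intro-all}, and it implies Corollary \ref{intro-mostow} by Mostow rigidity.

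\begin{theorem}\label{main}
Let $\Gamma$ be a uniform lattice in $\Isom(\Hyp^n)$, $n\geq4$, which is filled by hypersurfaces. Let $\Delta$ be a finitely presented, residually finite group, and let $\Psi\colon\wh\Delta\to\wh\Gamma$ be an isomorphism. Then there is some $x\in\wh\Gamma$ with
$$x\,\Psi(\Delta)\,x^{-1}\leq\Gamma.$$
Equality holds in each of the following cases:
\begin{enumerate}
\item $\Delta$ is cohomologically good, or has virtual cohomological dimension at least $n$;
\item $\Delta$ is isomorphic to a lattice in $\Isom(\Hyp^n)$;
\item $n=4$.
\end{enumerate}
Moreover, the natural map $\mathrm{Out}(\Gamma)\to\mathrm{Out}(\wh\Gamma)$ is an isomorphism.
\end{theorem}

\begin{proof}
Identify $\Delta$ with its image under $\Psi$. Choose $G$ as in Convention \ref{setting}, and put $H=\Delta\cap\Pi$. By Lemma \ref{realization}, we may assume $H\leq G$ after a conjugation. Write an element of $\Delta$ as $y\gamma$, with $y\in\Pi$ and $\gamma\in\Gamma$. It normalizes $H$, so $H\leq G\cap yGy^{-1}$. By Lemma \ref{unique}, $y\in G$. Hence $\Delta\leq\Gamma$.

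A dense subgroup of finite index is the whole group. So equality holds once $[G:H]$ is finite. In case (1), $H$ has cohomological dimension $n$, whereas subgroups of infinite index in $G$ have smaller dimension. In case (2), $\Delta$ embeds in $\Gamma$ and so does not contain $\Z^2$. It is therefore a uniform lattice, and case (1) applies.

Suppose that $n=4$. For each wall $S$, the group $H$ acts on $T_S$ without a fixed point. Let $\mathcal H_0\subset\mathcal H$ consist of the hyperplanes which are edges of the minimal $H$--invariant subtrees of these trees. It is a nonempty finite union of $H$--orbits.

We claim that the $H$--stabilizer of each $\Theta\in\mathcal H_0$ acts cocompactly on $\Theta$. Let $W$ be its $G$--stabilizer. The edge $\Theta$ lies on the axis of some $g\in H$. Take a simplicial resolution $f\colon T'\to T_S$ as in Proposition \ref{rips} (1) for $g$. Let $e$ be an edge of the axis mapping into $\Theta$, with finitely generated stabilizer $B\leq H\cap W$. The group $H\cap\ol B$ lies in $G\cap\ol W=W$, so it fixes $f(e)$. By Lemmas \ref{splitting} (2) and \ref{duality}, we obtain $H_3(\ol B;\Z_p)\neq0$.

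Now $W$ is the fundamental group of a closed hyperbolic $3$--manifold. Its finitely generated subgroups are separable and good \cite{Agol,AFW}. So $\ol B=\wh B$, and $B$ has cohomological dimension three. Hence $B$ has finite index in $W$, which proves the claim.

Let $\Theta'\in\mathcal H$ cross some $\Theta\in\mathcal H_0$. By the claim, some element of $H$ has an axis in $\Theta$ which crosses $\Theta'$. This element is hyperbolic on the tree containing the edge $\Theta'$, and that edge lies on its axis. So $\Theta'\in\mathcal H_0$. The union of $\mathcal H$ is connected, being the $(n-1)$--skeleton of a tessellation by compact polytopes. Hence $\mathcal H_0=\mathcal H$. Thus $H$ acts cocompactly on that union, and therefore on $\Hyp^4$. So $[G:H]$ is finite, which settles case (3).

Finally, case (2) with $\Delta=\Gamma$ shows that $\mathrm{Out}(\Gamma)\to\mathrm{Out}(\wh\Gamma)$ is onto. If $y\gamma$ normalizes $\Gamma$, with $y\in\Pi$ and $\gamma\in\Gamma$, then $y$ normalizes $G=\Gamma\cap\Pi$. So $y\in G$ by Lemma \ref{unique}, and the map is injective.
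\end{proof}

\end{document}
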